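# Low-error extractors for affine, local and polynomial sources of polylogarithmic entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $d$, we construct a polynomial-time extractor for $n$-bit sources sampled by degree-$d$ polynomials over $\mathbb F_2$. It works for min-entropy $k\ge\mathrm{polylog}(n)$, outputs $k^{\Omega(1)}$ bits, and has error $2^{-k^{\Omega(1)}}$. For $d\ge3$, earlier explicit extractors needed entropy $n-o(\log n)$, and about $\sqrt n$ even for $d$-local sources. The error bound is new already for affine sources. We also obtain negligible-error extractors for $\mathsf{AC}^0$ sources of entropy $n^\delta$, for every $\delta>0$, and for space-$s$ sources of entropy $s\cdot\mathrm{polylog}(n)$.

## 1. Introduction

Write $\mathbb F=\mathbb F_2$. A *degree-$d$ source* is a random variable $X=P(y)\in\mathbb F^n$, where $y$ is a uniform bit string of any length and each coordinate of $P$ is a polynomial of degree at most $d$. Degree-one sources are the *affine sources*. A source is *$d$-local* if each coordinate depends on at most $d$ bits of $y$; it is then a degree-$d$ source. An *extractor with error $\varepsilon$* for a class of sources maps each of them to within statistical distance $\varepsilon$ of uniform. *Explicit* means computable in deterministic polynomial time.

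Alrabiah, Chattopadhyay, Goodman, Li and Ribeiro [ACGLR] showed that random low-degree polynomials extract from local sources of min-entropy far below $\sqrt n$. They also showed that the usual reduction to affine sources cannot pass $\sqrt n$, and they named explicit extractors below this barrier as the end goal.

### Previous results

Chandrasekaran, Goodman and Zuckerman [CGZ] recently reached that goal for degree two, with polynomially small error. The table lists the best earlier explicit constructions known to us.

| Source | Min-entropy needed | Reference |
|---|---|---|
| degree $d\ge3$ | about $n-\sqrt{\log n}$ | [CGG] |
| $d$-local, $d\ge3$ | about $\sqrt n$ | [DW, Vio, Li16] |
| degree 2, error $n^{-\Omega(1)}$ | $\mathrm{polylog}(n)$ | [CGZ] |
| affine, constant error | $O(\log n)$ | [Li23] |
| affine, error $n^{-\Omega(1)}$ | $\mathrm{polylog}(n)$ | [Li16] |
| $\mathsf{AC}^0$, error $n^{-\Omega(1)}$ | $n^{1/3+\delta}$ | [CGZ] |
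| space $s$, negligible error | $n^{1/2+\delta}s^{1/2-\delta}$ | [CG] |

Negligible error, meaning $n^{-\omega(1)}$, has been a separate obstacle. The classical low-error affine extractors need entropy $\Omega(n/\sqrt{\log\log n})$ [Bou, Yeh, Li11]. Recent work gives low-error sumset extractors for every constant entropy rate [Li26], and low-error two-source extractors for entropy $n^{1-\alpha}$ with some constant $\alpha>0$ (Doron and Goodman, as reported in [Li26]). We know of no earlier explicit affine extractor with negligible error for entropy below $\sqrt n$.

### New results

**Theorem 1.** For every $d\ge1$ there are $C,c>0$ such that the following holds for all large $n$ and all $k$ with $(\log n)^C\le k\le n$. There is an explicit function $\mathrm{Ext}:\mathbb F^n\to\mathbb F^\mu$, with $\mu\ge k^c$, that is an extractor with error $2^{-\mu}$ for degree-$d$ sources $P(y)$ of min-entropy at least $k$.

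Moreover, let $\Gamma$ be any polynomial map of degree at most $\mu$ with $\mu$ output bits. Then $(\mathrm{Ext}(P(y)),\Gamma(y))$ is $2^{-\mu}$-close to $(U_\mu,\Gamma(y))$, where $U_\mu$ is uniform and independent of $y$.

**Corollary 2.** There are explicit extractors for the following classes.

1. **$d$-local sources**, for any constant $d$: entropy $k\ge(\log n)^{C}$, output length $k^{\Omega(1)}$, error $2^{-k^{\Omega(1)}}$.
2. **Affine sources**: entropy $k\ge(\log n)^C$, output length $k-k^{1-\Omega(1)}$, error $2^{-k^{\Omega(1)}}$.
3. **Sources sampled by $\mathsf{AC}^0$ circuits** of any fixed depth and polynomial size: entropy $n^\delta$ for any constant $\delta>0$, output length $n^{\Omega(1)}$, error $2^{-n^{\Omega(1)}}$.
4. **Space-$s$ sources**, $s\ge1$: entropy $k\ge s(\log n)^C$, output length $(k/s)^{\Omega(1)}$, error $2^{-(k/s)^{\Omega(1)}}$.

The exponents depend on $d$ and are not optimized. Unlike the non-explicit extractor of [ACGLR], ours is not itself a constant-degree polynomial.

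### Outline and credit

The proof has two main ideas.

**Reducing any constant degree to the affine case, a few hashes at a time (Sections 3–5).** We decompose the source into pieces whose top derivative has high rank. We then construct $N=\mathrm{poly}(n)$ linear hashes $L_s$. On each piece, half of them are *good*: every nonzero combination of their output bits has rank far larger than the number of output bits. Given one good hash and a few arbitrary others, this surplus lets us partition the input space into subspaces on which all these hashes are affine and the good one is uniform. The source itself never becomes affine, so the barrier of [ACGLR] does not apply.

**Obtaining low error (Sections 6–7).** Earlier extractors for polylogarithmic entropy combine the hashes with a resilient function, which forces polynomially large error. We instead use the source to elect a small committee $W(x)\subseteq[N]$ that contains a good index except with negligible probability. We output $G_{W(x)}(x)$, where $G_w$ extracts whenever the fixed set $w$ contains a good index.

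The difficulty is that $W$ depends on the source. However, each event $\{W=w\}$ is approximately a low-degree polynomial. We make the correlation of $G_w$ with such polynomials so small that we can sum over all committees $w$. This step relies on the recent correlation bounds of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola [CHLLTV].

Several ingredients adapt known ideas. Input reduction is from [CGG], and lowering degree on subspaces follows [CT]. For degree two, [CGZ] use a related dichotomy and a related object called a rank combiner. Sidon sets also appear there, and we claim no priority for the quadratic case of Sections 3–4. Lemma 6 is in the spirit of results on locally linearly dependent operators [BŠ]. Section 6 is a variant of known correlation breakers [Coh, CGL, Li16]. The election is Feige's lightest-bin protocol [Fei], used for extractors by Li [Li15]; see also [BCDT] for low-error condensers.

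## 2. Preliminaries

Logarithms are base two. Variables under $\Pr$ and $\mathbb E$ are uniform unless stated otherwise. We identify an affine space with a vector space by choosing an origin.

We say that $V$ *splits with error $\varepsilon$* into cells with some property if $V$ has a partition into affine subspaces (cells) in which the cells lacking the property cover at most an $\varepsilon$ fraction of $V$. Splittings can be composed, and their errors add.

Let $P:V\to\mathbb F^n$ have degree at most $e$, where $e\ge1$, and put $\Delta_vP(y)=P(y+v)+P(y)$. The derivative
$$\partial^eP(v_1,\dots,v_e)=\Delta_{v_1}\cdots\Delta_{v_e}P(y)$$
is multilinear and independent of $y$. For vectors $v_1,\dots,v_r$ and $S\subseteq[r]$, write $v_S=(v_i)_{i\in S}$ and $\Delta_S=\prod_{i\in S}\Delta_{v_i}$. Then
$$P\Big(y+\sum_{i=1}^r u_iv_i\Big)=\sum_{|S|\le e}\Delta_SP(y)\prod_{i\in S}u_i.\tag{1}$$
For $|S|=e$ the coefficient is $\partial^eP(v_S)$. For $|S|=e-1$ it is $\Delta_SP(0)+\partial^eP(v_S,y)$.

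The *bias* of a multilinear form $\tau:V^e\to\mathbb F$ is
$$\mathrm{bias}(\tau)=\mathbb E(-1)^{\tau(v_1,\dots,v_e)}=\Pr[\tau(v_1,\dots,v_{e-1},\cdot)\equiv0].$$
The "rank" in the outline is the analytic rank $-\log\mathrm{bias}(\tau)$.

We use four known results.

**Fact A** [CHLLTV, Theorem 1]. For odd $\ell$, let $f$ be the XOR of $R$ majorities on disjoint blocks of $\ell$ bits. Every polynomial $p$ over $\mathbb F$ of degree at most $D$ satisfies $|\mathbb E(-1)^{f+p}|\le(4D/\sqrt\ell)^R$.

**Fact B** [Raz]. Consider a depth-3 circuit with $S$ AND/OR gates of unbounded fan-in and with free negations. For every input distribution and integer $a\ge1$, some polynomial over $\mathbb F$ of degree at most $a^3$ agrees with the circuit except with probability $S2^{-a}$.

**Fact C** [RRV, AGHP]. For all $\ell,m$ and $\theta>1$, put $\sigma=\ell\lceil\ell/\ln\theta\rceil$. One can find, in time $\mathrm{poly}(m,\sigma)$, sets $S_1,\dots,S_m\subseteq[\sigma]$ of size $\ell$ with $\sum_{j<i}2^{|S_i\cap S_j|}\le\theta m$ for all $i$. There are also explicit $\eta$-biased generators $\mathbb F^\ell\to\mathbb F^n$ with $\ell=O(\log(n/\eta))$.

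**Fact D** (XOR lemma). If the expectations of each character under two distributions on $\mathbb F^t$ differ by at most $\eta$, their statistical distance is at most $2^{t/2-1}\eta$.

The next lemma uses the method of Lovett [Lov].

**Lemma 3.**

(a) Let $\Phi$ be a vector-valued multilinear map on $V^r$. Let $\Psi$ be a sum of multi-affine maps, each of which ignores some argument. Then $\Pr[\Phi+\Psi=0]\le\Pr[\Phi=0]$.

(b) Let each $\Phi_j$ be a vector-valued multilinear function of some subset of $v_1,\dots,v_r$. Then $\Pr[\forall j:\Phi_j=0]\ge\prod_j\Pr[\Phi_j=0]$.

*Proof.* An affine system has at most as many solutions as its homogeneous part. For (a), take the linear part in each argument in turn. This never decreases the probability of vanishing, and it ends at $\Phi$.

For (b), give each $j$ an independent uniform shift $t^j\in V^r$. The product equals $\mathbb E_t\Pr_v[\forall j:\Phi_j(v+t^j)=0]$. Fix the shifts. Setting all their $i$-th components to zero makes the equations involving $v_i$ homogeneous in $v_i$, and leaves the other equations unchanged. So the probability does not decrease. Do this for each $i$. ∎

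The following is Trevisan's extractor [Tre, RRV], specialized to subspaces.

**Lemma 4.** For $n,m,a\ge1$ and $\theta>1$ there are explicit linear maps $R_z:\mathbb F^n\to\mathbb F^m$, indexed by $z\in\mathbb F^\sigma$, where $\sigma=\ell\lceil\ell/\ln\theta\rceil$ and $\ell=O(a+\log(nm))$, with the following property. If $U$ is a subspace with $\dim U\ge\theta m+a+\log m+1$, then $\Pr_z[R_z(U)\ne\mathbb F^m]\le2^{-a}$.

*Proof.* Take the sets and the generator $\gamma$ of Fact C, with $\eta=2^{-a}/(2m)$. Let row $i$ of $R_z$ be $\gamma(z|_{S_i})$. We need the rows to be linearly independent modulo $U^\perp$.

Fix $z$ outside $S_i$. The earlier rows then take at most $\theta m$ values in total. Together with $U^\perp$, these values span a subspace of codimension $j\ge a+\log m+1$. Row $i$ lies in it with probability at most $2^{-j}+\eta\le2^{-a}/m$. Sum over $i$. ∎

## 3. Regular maps

For $e\ge1$, call $P$ *$(e,K)$-regular* if $\deg P\le e$ and $\Pr[\partial^eP(v_1,\dots,v_e)=0]\le2^{-K}$.

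**Lemma 5.** Put $\kappa_1=K$ and $\kappa_e=2K\kappa_{e-1}^e$. Let $P:V\to\mathbb F^n$ be injective of degree at most $e$, with $\dim V=\kappa_e$. Then $V$ splits with error $0$ into cells on each of which $P$ is $(e',K)$-regular for some $1\le e'\le e$.

*Proof.* For $e=1$, injectivity gives $\Pr[\partial^1P=0]=2^{-K}$.

Let $e\ge2$, and suppose $P$ is not $(e,K)$-regular. Put $r=\kappa_{e-1}$ and choose $v_1,\dots,v_r$ at random. By Lemma 3(b), with probability at least $2^{-Kr^e}$ we have $\partial^eP(v_S)=0$ for all $|S|=e$. The vectors are dependent with probability less than $2^{r-\kappa_e}\le2^{-Kr^e}$. So some independent choice satisfies all the equations. By (1), $P$ has degree at most $e-1$ on every coset of their span. Apply induction to each coset. ∎

## 4. Short hashes of high rank

A set of integers is *Sidon* if each nonzero integer is a difference of two of its elements in at most one way. The numbers $E_i=i+2\nu i^2$, for $i\in[\nu]$, form a Sidon set. Indeed, $E_i-E_j$ modulo $2\nu$ determines $i-j$, after which the difference determines $i+j$ when $i\neq j$. All $E_i$ are at most $E=3\nu^3$. Define the row vector
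$$H(z)=(z^{E_1},\dots,z^{E_\nu}).$$

**Lemma 6.** Let $\mathbb K$ be a field, and let $\mathcal A$ be the span of $\Lambda$ matrices over $\mathbb K$ with $\nu$ rows. For all but at most $\Lambda E$ values $\alpha\in\mathbb K$, every $A\in\mathcal A$ with $H(\alpha)A=0$ has rank at most $\binom\Lambda2$.

*Proof.* Let $A_1,\dots,A_\Lambda$ span $\mathcal A$, and let $M(z)$ be the matrix with rows $H(z)A_j$. Let $r$ be its rank over $\mathbb K(z)$. Fix a nonzero $r\times r$ minor $f(z)$, taking $f=1$ if $r=0$. Then $\deg f\le\Lambda E$. We prove the claim for every $\alpha$ with $f(\alpha)\ne0$.

Cramer's rule gives $\Lambda-r$ polynomial vectors in the left kernel of $M(z)$ whose coordinates outside the rows of the minor form the matrix $f(z)I$. At $z=\alpha$ they form a basis of the left kernel of $M(\alpha)$. Hence, if $A=\sum_jc_jA_j$ satisfies $H(\alpha)A=0$, there are polynomials $\phi_j$ with $\phi_j(\alpha)=c_j$ such that $A(z)=\sum_j\phi_j(z)A_j$ satisfies $H(z)A(z)=0$ identically.

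Choose a basis $\psi_1,\dots,\psi_l$ of the $\mathbb K$-span of the $\phi_j$ whose members have distinct degrees. Here $l\le\Lambda$. Write $A(z)=\sum_{j\le l}\psi_j(z)B_j$ with constant matrices $B_j$, and stack these vertically into a matrix $B$. Every column of $B$ lies in the kernel of the linear map
$$\mathbb K^{l\nu}\to\mathbb K[z],\qquad (b_{ji})\mapsto\sum_{j,i}b_{ji}\,\psi_j(z)z^{E_i}.$$

The rank of this map is at least the number of distinct values of $\deg\psi_j+E_i$. Two distinct translates of a Sidon set share at most one point, so there are at least $l\nu-\binom l2$ such values. Thus $\operatorname{rank}B\le\binom l2$. Finally, the rows of $A=A(\alpha)$ are linear combinations of rows of $B$. ∎

In the next proposition, it is essential that $\rho$ may be much larger than both $m$ and $\log N$.

**Proposition 7.** Fix $d$. Let $n$ be large, and let $m\ge\log n$ and $\rho\ge1$ be integers. There is $K=(m\rho)^{O_d(1)}$ such that, if $K\le n$, the following holds. There are explicit linear maps $L_1,\dots,L_N:\mathbb F^n\to\mathbb F^m$, with $N$ a power of two and $n\le N\le n^{O(1)}$, such that for every $(e,K)$-regular $P:V\to\mathbb F^n$ with $e\le d$, at least $N/2$ indices $s$ satisfy
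$$\mathrm{bias}(\lambda\cdot L_s\partial^eP)\le2^{-\rho}\quad\text{for all nonzero }\lambda\in\mathbb F^m.\tag{2}$$

We call such an index *good* for $P$.

*Proof.* Let $\mathbb K$ be the field of size $q=2^{\lceil8\log n\rceil}$. Put
$$m'=2m^2,\quad n'=m'\log q,\quad r=\rho n'+2,\quad\Lambda=m'r^{d-1},\quad K=\Lambda^2+2r+4.$$
Take $\nu=m'n$, and index the Sidon exponents as $E_{ji}$ with $j\in[m']$ and $i\in[n]$. For $\alpha\in\mathbb K$ define
$$S_\alpha:\mathbb F^n\to\mathbb K^{m'}\cong\mathbb F^{n'},\qquad(S_\alpha x)_j=\sum_i\alpha^{E_{ji}}x_i.$$
Take $R_z:\mathbb F^{n'}\to\mathbb F^m$ from Lemma 4 with $a=2$ and $\theta=m$. Its seed length is $O(\log m)$. The maps $L_s$ are the compositions $R_zS_\alpha$, indexed by all pairs $(\alpha,z)$.

For $v\in V^{e-1}$, let $A_v$ be the matrix of the linear map $\partial^eP(v,\cdot):V\to\mathbb F^n$. (For $e=1$ there is just one $v$, the empty tuple.) Regularity says that $\mathbb E_v2^{-\operatorname{rank}A_v}\le2^{-K}$, so
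$$\Pr_v[\operatorname{rank}A_v\le K/2]\le2^{-K/2}.\tag{3}$$
Call $v$ a *witness* for $\alpha$ if the image of $S_\alpha A_v$ has $\mathbb F$-dimension less than $m'$. Call $\alpha$ *bad* if at least a $2^{-\rho n'}$ fraction of all $v$ are witnesses for it.

**Step 1: at most $q/4$ values of $\alpha$ are bad.** Choose random linear maps $G_1,\dots,G_{e-1}:\mathbb F^r\to V$. The tuples $v(u)=(G_1u,\dots,G_{e-1}u)$, for $u\ne0$, are uniform and pairwise independent.

Fix a bad $\alpha$. The expected number of $u$ for which $v(u)$ is a witness is at least $3$. By Chebyshev's inequality, there is such a $u$ with probability at least $2/3$. By (3), with probability at least $3/4$ all the matrices $A_{v(u)}$ have rank greater than $K/2\ge\binom\Lambda2$. Both events hold with probability at least $1/4$.

Suppose they do, and let $v=v(u)$ be a witness. The $\mathbb K$-rank of $S_\alpha A_v$ is at most the $\mathbb F$-dimension of its image, so $\xi S_\alpha A_v=0$ for some nonzero row vector $\xi\in\mathbb K^{m'}$. Equivalently,
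$$H(\alpha)(\xi\otimes A_v)=0,$$
where $\xi\otimes A_v$ is the vertical stack of the matrices $\xi_jA_v$. This stack has the same rank as $A_v$, which exceeds $\binom\Lambda2$.

By multilinearity, all matrices $\xi\otimes A_{v(u)}$ lie in the $\mathbb K$-span of $m'r^{e-1}\le\Lambda$ matrices that depend only on the $G_i$. So $\alpha$ is one of the at most $\Lambda E$ exceptions in Lemma 6 for this span. Averaging over the $G_i$, the number of bad $\alpha$ is at most $4\Lambda E\le12n^7\le q/4$.

**Step 2: if $\alpha$ is not bad, three quarters of the seeds $z$ give (2).** Let $\mathcal B\subseteq\mathbb F^{n'}$ be the span of all $\beta$ with
$$\mathrm{bias}(\beta\cdot S_\alpha\partial^eP)=\Pr_v[\beta\cdot S_\alpha A_v=0]>2^{-\rho}.$$
Apply Lemma 3(b) to a basis of $\mathcal B$ consisting of such vectors. It shows that the image of $S_\alpha A_v$ lies in $\mathcal B^\perp$ for at least a $2^{-\rho n'}$ fraction of $v$. Since $\alpha$ is not bad, one of these $v$ is not a witness. Therefore $\dim\mathcal B^\perp\ge m'$.

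By Lemma 4, $R_z(\mathcal B^\perp)=\mathbb F^m$ for at least three quarters of the $z$. For such $z$ and any $\lambda\ne0$, we have $R_z^{\mathsf T}\lambda\notin\mathcal B$, which gives (2).

The fraction of good pairs $(\alpha,z)$ is thus at least $9/16$. ∎

## 5. Linearization

**Lemma 8.** For $e,M,a\ge1$ there is $\rho_e\le(2Ma)^{O_e(1)}$, increasing in $e$, with the following property. Let $Z=(Y,Y')$ be a map on $V$ of degree at most $e$ with at most $M$ output bits, of which $Y$ has $m\ge1$. Suppose
$$\mathrm{bias}(\lambda\cdot\partial^eY)\le2^{-\rho_e}\quad\text{for all }\lambda\ne0.$$
Then $V$ splits with error $(e-1)2^{-a}$ into cells on which $Z$ is affine and $Y$ is onto $\mathbb F^m$.

*Proof.* Put $\rho_1=1$. For $e=1$ the hypothesis says that no nonzero combination of the bits of $Y$ is constant, so $Y$ is onto.

For $e\ge2$, put $r=M+\rho_{e-1}+e+a$ and $\rho_e=3Mr^e$. We first find $v_1,\dots,v_r\in V$ such that:

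1. $\partial^eZ(v_S)=0$ for all $|S|=e$;
2. the linear forms $y\mapsto\partial^eY_i(v_S,y)$, for $i\in[m]$ and $|S|=e-1$, are linearly independent;
3. $v_1,\dots,v_r$ are linearly independent.

Choose the vectors at random. Each equation in condition 1 holds with probability at least $2^{-M}$. By Lemma 3(b), all hold with probability at least $2^{-Mr^e}$.

If condition 2 fails, then $\sum_S\lambda_S\cdot\partial^eY(v_S,\cdot)\equiv0$ for some family $(\lambda_S)$ with a nonzero member $\lambda_{S_0}$. Fix the family and the vectors $v_i$ with $i\notin S_0$. Every term with $S\ne S_0$ ignores one of the remaining vectors. By Lemma 3(a), the sum vanishes with probability at most $\mathrm{bias}(\lambda_{S_0}\cdot\partial^eY)\le2^{-\rho_e}$. There are at most $2^{Mr^e}$ families, so condition 2 fails with probability at most $2^{-2Mr^e}$.

Since $e\ge2$, every bias is at least $\Pr[v_1=0]$, so $\dim V\ge\rho_e$. Thus condition 3 fails with probability at most $2^{r-\rho_e}\le2^{-2Mr^e}$. As $2\cdot2^{-2Mr^e}<2^{-Mr^e}$, suitable vectors exist.

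Partition $V$ into cosets of their span. By condition 1 and (1), $Z$ has degree at most $e-1$ on every coset. By condition 2, for uniform $y$ the coefficients of degree $e-1$ in $u\mapsto Y(y+\sum u_iv_i)$ are jointly uniform.

Fix $\lambda\ne0$. On a random coset, the $(e-1)$-st derivative of $\lambda\cdot Y$ is therefore
$$\tau(w_1,\dots,w_{e-1})=\sum_{|S|=e-1}c_S\det{}_S(w_1,\dots,w_{e-1}),$$
where the $c_S$ are independent uniform bits, $w_j\in\mathbb F^r$, and $\det_S$ is the minor on coordinates $S$. Hence
$$\mathbb E\,\mathrm{bias}(\tau)=\Pr[w_1,\dots,w_{e-1}\text{ are dependent}]\le2^{e-r}.$$
By Markov's inequality and a union bound over $\lambda$, the hypothesis for degree $e-1$ fails on at most a $2^{M+\rho_{e-1}+e-r}=2^{-a}$ fraction of the cosets. Apply induction to the others. ∎

## 6. Breaking correlations

We need a correlation breaker whose guarantee holds exactly on affine subspaces, so that Fact A can be applied there.

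**Lemma 9.** For large $g$, put $b=2g^5$. There is an explicit function $\mathrm{CB}_g:\mathbb F^{g^8}\times\mathbb F^g\to\mathbb F^b$ with the following property. Let $Y^0,\dots,Y^t:V\to\mathbb F^{g^8}$ be affine maps, with $t\le g$ and $Y^0$ onto. Let $s^0,\dots,s^t\in\mathbb F^g$ satisfy $s^j\ne s^0$ for $j\ge1$. Then $V$ splits with error $2^{-g}$ into cells on which $\mathrm{CB}_g(Y^0,s^0)$ is affine and onto, and $\mathrm{CB}_g(Y^j,s^j)$ is constant for every $j\ge1$.

*Proof.* **Construction.** Put $\sigma=g^3$. Lemma 4, with $\theta=2$ and $a=2g$, gives maps $R_z:\mathbb F^{g^8}\to\mathbb F^b$. Their seed length is $O(g^2)$, and we pad it to $\sigma$. On any subspace of dimension at least $3b$, the map $R_z$ is onto except with probability $2^{-2g}$.

Define $f_0,f_1:\mathbb F^b\to\mathbb F^\sigma$ as follows. The map $f_0$ returns the first $\sigma$ bits. The map $f_1$ reads its input as two vectors in $(\mathbb F_{2^\sigma})^{g^2}$ and returns their inner product.

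Each nonzero combination of the bits of $f_1$ is a nondegenerate bilinear form. It has correlation $2^{-b/2}$ with every affine function, and hence bias at most $2^{j-b/2}$ on every affine subspace of codimension $j$. By Fact D,
$$f_1\text{ is }2^{-2g}\text{-close to uniform on every affine subspace of codimension at most }g\sigma.\tag{4}$$

Given $(Y,s)$, let $\bar s\in\mathbb F^{2g}$ be $s$ followed by its complement. Let $Q_0$ be the first $b$ bits of $Y$. For $i=1,\dots,2g$, set
$$z_i=f_{\bar s_i}(Q_{i-1}),\qquad Q_i=R_{z_i}Y.$$
Output $Q_{2g}$.

**Analysis.** A superscript $j$ refers to the computation on $(Y^j,s^j)$. Let $J_i$ be the set of $j$ such that $\bar s^0_{i'}=1$ and $\bar s^j_{i'}=0$ for some $i'\le i$. Then $J_0=\emptyset$ and $J_{2g}=[t]$.

Let $\mathcal P_i$ partition $V$ according to the values of $Q^j_{i'}$ for all $j$ and all $i'<i$, together with the values of $Q^j_i$ for $j\in J_i$. Once the values from one round are fixed, those of the next round are affine. So the cells of $\mathcal P_i$ are affine subspaces of codimension at most $(2g+1)(g+1)b$, and every $Q^j_i$ is affine on each of them.

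Call a cell of $\mathcal P_i$ *live* if $Q^0_i$ is onto on it. The only cell of $\mathcal P_0$ is live. It suffices to show that, within each live cell $C$ of $\mathcal P_{i-1}$, the non-live cells of $\mathcal P_i$ cover at most a $2^{1-2g}$ fraction. Then $\mathcal P_{2g}$ has error at most $2g\cdot2^{1-2g}\le2^{-g}$.

On $C$, the seed $z^j_i$ is constant for $j\in J_{i-1}$ and affine for $j\in J_i\setminus J_{i-1}$. Fix the latter seeds, obtaining an affine subspace $C'\subseteq C$ of codimension at most $g\sigma$. If $\bar s^0_i=0$, then $C'=C$ and $z^0_i$ is uniform on it. If $\bar s^0_i=1$, then $z^0_i$ is $2^{-2g}$-close to uniform on $C'$, by (4).

On $C'$, all the maps $Q^j_{i-1}$ are affine, and so are the maps $Q^j_i$ with $j\in J_i$. Thus the cells of $\mathcal P_i$ inside $C'$ are cosets of a *single* subspace $U$. Let $U'$ be the image of $U$ under the linear part of $Y^0$. Then
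$$\dim U'\ge g^8-(2g+1)(g+1)b\ge3b.$$
A cell inside $C'$ is live exactly when its value $z$ of $z^0_i$ satisfies $R_z(U')=\mathbb F^b$. This fails on at most a $2^{-2g}+2^{-2g}$ fraction of $C'$. ∎

## 7. The extractor

### Parameters

Fix $d$, let $n$ be large, and let $h\ge\log^2n$ be a power of two. Put
$$\mu=h/4,\qquad g_1=h^3,\qquad D=h^{35},\qquad g_2=h^{75},\qquad m=g_2^8.$$
Then choose, in order:

- $\rho=\rho_d$ from Lemma 8, with $M=(g_2+1)m$ and $a=g_2+d$;
- $K$ and $L_1,\dots,L_N$ from Proposition 7;
- $\kappa=\kappa_d$ from Lemma 5.

There is a constant $A=A(d)$ with $h\le K\le\kappa\le h^A/3$. Given $k$, let $h$ be the largest power of two with $h^A\le k$. If $(\log n)^{3A}\le k\le n$, then $h\ge\log^2n$, $K\le n$, $k\ge3\kappa$, and $\mu\ge k^{1/(2A)}$. Also $\log N=O(\log n)\le h/10$.

### Construction

For $g\in\{g_1,g_2\}$, encode each $s\in[N]$ as a distinct $g$-bit string, and put
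$$Q_s^{(g)}(x)=\mathrm{CB}_g\big(\text{the first }g^8\text{ bits of }L_sx,\ s\big).$$

Let $\Phi:\mathbb F^{2g_2^5}\to\mathbb F^\mu$ compute its output bits from disjoint groups of input bits. Each output bit is the XOR of $h^3$ majorities on disjoint blocks of $64D^2+1$ bits. This uses fewer than $g_2$ input bits in total.

On input $x$:

1. Use $B=N/h$ bins. Put each $s\in[N]$ into the bin $\beta_s(x)$ named by the first $\log B$ bits of $Q_s^{(g_1)}(x)$.
2. Let $W(x)$ be the set of members of the first bin with at most $h$ members. Such a bin exists by averaging.
3. Output $\mathrm{Ext}(x)=G_{W(x)}(x)$, where
$$G_w(x)=\sum_{s\in w}\Phi\big(Q_s^{(g_2)}(x)\big).$$

This takes time $\mathrm{poly}(n)$.

### Analysis for a regular map

Fix an $(e,K)$-regular map $P:V\to\mathbb F^n$ with $e\le d$. We view every function of $x$ as a function of $y\in V$ through $x=P(y)$. The set of good indices depends on $P$ but not on $y$.

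**Lemma 10 (isolation).** Let $g\in\{g_1,g_2\}$, let $s$ be good, and let $J\subseteq[N]\setminus\{s\}$ have size at most $g$. Then $V$ splits with error $2^{1-g}$ into cells on which $Q_s^{(g)}$ is affine and onto, and $Q_j^{(g)}$ is constant for all $j\in J$.

*Proof.* Apply Lemma 8 to $Y=L_sP$ and $Y'=(L_jP)_{j\in J}$. Its error is at most $2^{-g_2}$. Apply Lemma 9 on each successful cell. ∎

**Lemma 11 (the election succeeds).** $W$ contains a good index except with probability $2^{-h/2}$.

*Proof.* Fix $N/2$ good indices and one bin, and put $t=4h$. By Lemma 10 and induction on $j$, any $j\le t$ of these indices all land in the bin with probability within $j2^{1-g_1}$ of $B^{-j}$.

Truncate inclusion–exclusion at the even level $t$. The probability that none of the indices lands in the bin is at most
$$\sum_{j=0}^t(-1)^j\binom{N/2}{j}B^{-j}+N^t\,t\,2^{1-g_1}.$$
The last term is at most $2^{-h}$. The Bonferroni inequality at level $t+1$, applied to independent events, bounds the sum by
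$$(1-1/B)^{N/2}+\binom{N/2}{t+1}B^{-t-1}\le\exp(-h/2)+\frac{(h/2)^{t+1}}{(t+1)!}\le\exp(-h/2)+2^{-h}.$$
There are at most $2^{h/10}$ bins. So, except with probability $2^{-h/2}$, every bin contains a good index. ∎

**Lemma 12 (the election has low degree).** For each $w\subseteq[N]$ with $|w|\le h$, there is a polynomial $p_w$ on $V$ of degree at most $D$ with
$$\Pr[p_w\ne\mathbf 1_{W=w}]\le(2B+1)2^{-h^3}.$$

*Proof.* Each $\beta_s$ depends on only $g_1^8=h^{24}$ linear forms in $x$. Hence, for $|I|\le h+1$, the indicator that all $s\in I$ land in a given bin has degree at most $d(h+1)h^{24}$ in $y$. Treat these indicators as the inputs of a circuit.

The event that a bin has more than $h$ members is a single OR of inputs. The event $W=w$ says that, for some bin $\beta$, all earlier bins have more than $h$ members, and $\beta_s=\beta$ holds exactly for $s\in w$. This is a depth-3 circuit with at most $2B+1$ gates. Fact B, with $a=h^3$, gives a polynomial of degree at most $h^9\cdot d(h+1)h^{24}\le D$ in $y$. ∎

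**Lemma 13 (a fixed committee is hard).** Suppose $|w|\le h$ and $w$ contains a good index. For every nonzero $\lambda\in\mathbb F^\mu$ and every polynomial $p$ on $V$ of degree at most $D$,
$$\big|\mathbb E(-1)^{\lambda\cdot G_w+p}\big|\le2^{1-h^3}.$$

*Proof.* Let $s\in w$ be good. Apply Lemma 10 with $g=g_2$ and $J=w\setminus\{s\}$. On a successful cell, $G_w$ equals $\Phi(Q_s^{(g_2)})$ plus a constant, and the bits of $Q_s^{(g_2)}$ extend to a system of affine coordinates.

Choose $i$ with $\lambda_i=1$, and fix all coordinates outside the group read by the $i$-th bit of $\Phi$. What remains of $\lambda\cdot G_w+p$ is the XOR of $h^3$ majorities plus a polynomial of degree at most $D$. By Fact A, its bias is at most $2^{-h^3}$ in absolute value. The unsuccessful cells contribute at most $2^{1-g_2}\le2^{-h^3}$. ∎

Now fix $\lambda\ne0$ and a polynomial $p$ of degree at most $D$. Let $w$ be as in Lemma 13. Replace $\mathbf 1_{W=w}$ by $p_w$, and use the identity $p_w=\frac12(1-(-1)^{p_w})$ between real-valued functions. Lemmas 12 and 13 give
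$$\Big|\mathbb E\big[\mathbf 1_{W=w}(-1)^{\lambda\cdot G_w+p}\big]\Big|\le(2B+3)2^{-h^3}\le N2^{-h^3}.$$
There are at most $(N+1)^h\le2^{h^2}$ such sets $w$. Summing over them, and using Lemma 11 for the remaining committees, we obtain
$$\big|\mathbb E(-1)^{\lambda\cdot\mathrm{Ext}(P(y))+p(y)}\big|\le2^{-h/2}+N2^{h^2-h^3}\le2^{-h/2}+2^{-h}.\tag{5}$$

### Proof of Theorem 1

Let $P:V\to\mathbb F^n$ be any map of degree at most $d$ whose output has min-entropy at least $k$. Choose a uniformly random affine map $\phi:\mathbb F^\kappa\to V$.

The points $\phi(u)$ are uniform and pairwise independent. So we may sample $y$ as $\phi(u)$ with $u$ uniform. Moreover, $P\circ\phi$ fails to be injective with probability at most $2^{2\kappa-k}\le2^{-h}$.

When $P\circ\phi$ is injective, Lemma 5 partitions $\mathbb F^\kappa$ into cells on which it is regular. Affine substitutions do not increase degree, so (5) applies on every cell. Therefore, for all $\lambda\ne0$ and all $p$ of degree at most $D$,
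$$\big|\mathbb E(-1)^{\lambda\cdot\mathrm{Ext}(P(y))+p(y)}\big|\le2^{-h/2}+2^{1-h}\le2^{1-h/2}.$$

Let $p$ range over the linear combinations of the bits of $\Gamma$. Characters with $\lambda=0$ have the same expectation under $(\mathrm{Ext}(P(y)),\Gamma(y))$ and $(U_\mu,\Gamma(y))$. All other characters have expectation zero under the second distribution. Fact D, on $2\mu=h/2$ bits, bounds the distance by $2^{h/4-1}\cdot2^{1-h/2}=2^{-\mu}$. ∎

## 8. Proof of Corollary 2

Part 1 is a special case of Theorem 1.

### Affine sources

We use the method of Gabizon, Raz and Shaltiel [GRS]. Take $\mathrm{Ext}$ from Theorem 1 for $d=1$ and entropy $k_0=\lceil\sqrt k\rceil$. It has output length $\mu=k^{\Omega(1)}$ and error $2^{-\mu}$. Put $a=\lceil\mu^{1/4}\rceil$, which is at least $\log n$ if $C$ is large. Put $\theta=1+1/a$ and
$$m=\lfloor(k-k_0-3a)/\theta\rfloor=k-k^{1-\Omega(1)}.$$
Lemma 4 gives maps $R_z:\mathbb F^n\to\mathbb F^m$ with seed length $\sigma=O(a^3)\le\mu/2$. Output $R_{z(x)}x$, where $z(x)$ consists of the first $\sigma$ bits of $\mathrm{Ext}(x)$.

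Let $X$ be affine of dimension at least $k$. For all but a $2^{-a}$ fraction of seeds $z$, the variable $R_zX$ is uniform. For such $z$, conditioning on $R_zX=v$ leaves an affine source of dimension at least $k_0$. Hence
$$\Pr[R_zX=v,\ z(X)=z]\ge2^{-m}(2^{-\sigma}-2^{-\mu}).$$
Summing over these $z$, every output $v$ has probability at least $2^{-m}(1-2^{-a})(1-2^{-\mu/2})$. The error is thus at most $2^{-a}+2^{-\mu/2}$. ∎

### $\mathsf{AC}^0$ sources

Let the sampler have depth $t$ and min-entropy at least $k=n^\delta$. Put $d=\lceil16/\delta\rceil$. We show that the source is $2^{-n^{\Omega(1)}}$-close to a mixture of degree-$d$ sources of min-entropy $n^{\delta/2}/16$. Theorem 1 then applies. The use of restrictions and hypercontractivity follows Viola [Vio].

Put $w=\lfloor n^{\delta/(8t)}\rfloor$. Apply a random restriction that leaves each input free with probability $p_1=(C_0w)^{-t}\ge n^{-\delta/4}$, where $C_0$ is a large absolute constant. By the switching lemma [Hås], all outputs become decision trees of depth at most $w$, except with probability $\mathrm{poly}(n)2^{-w}$. We may assume that no path queries a variable twice.

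**Degree.** Let $y$ be a uniform assignment to the free variables. Let $I$ contain each of these variables independently with probability $p_2=n^{-\delta/4}$. Reveal $y$ outside $I$; this is a second random restriction.

Now repeat the following step for as long as possible. Take the first path, in any of the trees, that is consistent with the revealed values and contains at least $d+1$ unrevealed variables. Reveal its first $d+1$ unrevealed variables. When the process stops, every output has degree at most $d$.

Call a round a *hit* if the newly revealed values agree with the chosen path. Given the past, this has probability $2^{-d-1}$. In a hit, the revealed variables all lie on the path that $y$ follows in that tree.

For fixed $y$, at most $nw^{d+1}$ sets of $d+1$ variables lie on such a path. The probability that $I$ contains $j$ disjoint ones is at most $(n(wp_2)^{d+1})^j\le2^{-j}$. This bounds the probability of $j$ hits. By a Chernoff bound, the process therefore lasts more than $2^{d+2}j$ rounds with probability $2^{-\Omega(j)}$. Take $j=\lceil n^{\delta/4}\rceil$.

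**Entropy.** Put $p=p_1p_2\ge n^{-\delta/2}$. Two independent completions of the combined restriction are $(1-p)$-correlated uniform strings. By hypercontractivity [O'D, Chapter 9], both lie in a given set of density $\eta$ with probability at most $\eta^{2/(2-p)}\le\eta^{1+p/2}$.

Summing over the fibers of the sampler, the restricted source has expected collision probability at most $2^{-pk/2}$. So, except with probability $2^{-pk/4}$, its min-entropy is at least $pk/8\ge n^{\delta/2}/8$. Revealing $O(n^{\delta/4})$ further input bits leaves min-entropy at least $n^{\delta/2}/16$. ∎

### Small-space sources

A space-$s$ source is the output of a random walk from a fixed start vertex through a graph with $n+1$ layers of at most $2^s$ vertices each. Every edge carries a probability and an output bit. Chattopadhyay and Goodman [CG] reduced such sources to affine sources. We include a proof of the form we need.

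Put $\tau=s+\lceil\log n\rceil+5$ and $r=\lfloor k/(4\tau)\rfloor$. Cut the walk into segments. A segment starting at $v$ *finishes* as soon as its output has probability less than $2^{-\tau}$ of being emitted, as a prefix, from $v$. The last segment may be unfinished.

From any vertex, at most $2n2^\tau$ strings can form a segment, because deleting the last bit leaves a string of probability at least $2^{-\tau}$. Walks with fewer than $r$ finished segments therefore emit at most $(2^{s+\tau+1}n)^r\le2^{k/2}$ different strings. Their total probability is at most $2^{-k/2}$.

Call a finished segment *atypical* if, given its start, its endpoint had probability less than $2^{1-\tau}$. Given the past, a segment is atypical with probability at most $n2^{s+1-\tau}\le1/16$. So at least half of the first $r$ segments are atypical with probability at most $2^r16^{-r/2}=2^{-r}$.

Condition on the endpoints of the first $r$ segments. By the Markov property, their outputs and the rest of the output are independent, and they occupy fixed positions. Each segment that is not atypical has min-entropy at least one. It is therefore a mixture of uniform distributions on two-point sets, and these sets are affine lines.

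Thus the source is $(2^{-k/2}+2^{-r})$-close to a mixture of affine sources of dimension at least $r/2$. For $k\ge s(\log n)^C$ with $C$ large, we have $r/2\ge\sqrt{k/s}$, and Theorem 1 applies. ∎
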